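\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\title[Inverse Spectral Problem at Fixed Curvature]{An Inverse Spectral Theorem for Hyperbolic Manifolds at Fixed Curvature}
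\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mukherjee recently showed that every finite increasing list is approximated by the first Laplace eigenvalues of closed $d$-manifolds of constant negative curvature. In his construction the curvature tends to $-\infty$ as the error tends to zero. We prescribe eigenvalues with the curvature held at $-1$. For $d=2$, every list $0<\lambda_1^*<\dots<\lambda_n^*<1/4$ is \emph{exactly} the beginning of the positive spectrum of a closed hyperbolic surface of each large genus, and the constant $1/4$ is sharp. For $d\ge3$, every list in $[0,\theta_d]$ is approximated by covers of degree $2^n$ of a fixed tower of congruence manifolds, where $\theta_3=975/1024$ and $\theta_d=d-2$ for $d\ge4$. These covers have injectivity radius logarithmic in the volume and no further eigenvalues below $\theta_d-\varepsilon$. No construction of large volume can go beyond $1$ when $d=3$, and no covers of the tower can go beyond $d-2$. The covers arise by regluing at random along totally geodesic hypersurfaces. A Crofton formula shows that this moves the low eigenvalues at a deterministic speed.
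\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Colin de Verdi\`ere \cite{CdV}, any finite strictly increasing list of positive numbers is the beginning of the positive Laplace spectrum of some metric on a given closed manifold of dimension $d\ge2$. Mukherjee \cite[Theorem~1.1]{Muk} proved an approximate version for metrics of constant curvature $\kappa<0$, with the topology left free. His manifolds degenerate to a weighted graph, and the target is reached by a rescaling under which $\kappa\to-\infty$. Normalized to curvature $-1$, all the prescribed eigenvalues tend to zero, so what is controlled is their ratios.

This leaves open which lists occur at a given curvature. We call a manifold \emph{hyperbolic} if $\kappa\equiv-1$, and write $0=\lambda_0(M)\le\lambda_1(M)\le\cdots$ for the eigenvalues of a closed manifold $M$. Put
\[
\theta_2=\frac14,\qquad \theta_3=\frac{975}{1024},\qquad \theta_d=d-2\quad(d\ge4).
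\]
For each $d\ge3$ we fix in Section~\ref{sec:tower} an explicit tower $(X_m)$ of closed orientable arithmetic hyperbolic $d$-manifolds with $\inj(X_m)\ge c_d\log\Vol(X_m)\to\infty$.

\begin{theorem}[Inverse spectral theorem at curvature $-1$]\label{thm:main}
Let $n\ge1$ and $\varepsilon>0$.
\begin{enumerate}
\item \emph{Exact prescription for $d=2$.} Let $0<\lambda_1^*<\dots<\lambda_n^*<1/4$. In every sufficiently large genus there is a closed, connected, orientable hyperbolic surface $M$ with
\[
\lambda_i(M)=\lambda_i^*\quad(1\le i\le n),\qquad \lambda_{n+1}(M)>\tfrac14-\varepsilon .
\]
\item \emph{Approximation for $d\ge3$.} Let $0\le\lambda_1^*\le\dots\le\lambda_n^*\le\theta_d$. For every sufficiently large $m$ there is a connected cover $M\to X_m$ of degree $2^n$ with
\[
|\lambda_i(M)-\lambda_i^*|<\varepsilon\quad(1\le i\le n),\qquad \lambda_{n+1}(M)>\theta_d-\varepsilon .
\]
\end{enumerate}
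Moreover, the range in \emph{(1)} cannot be extended beyond $1/4$, and for $d\ge4$ the range in \emph{(2)} cannot be extended beyond $\theta_d$.
\end{theorem}

Part (2) cannot be exact, since Mostow rigidity leaves only countably many manifolds. Rescaling gives Mukherjee's approximation theorem for an arbitrary list, with any one curvature $\kappa<-\lambda_n^*/\theta_d$ serving for all $\varepsilon$. There is no error when $d=2$ and no collapse when $d\ge3$ (Corollary~\ref{cor:scale}).

The theorem can also be read as a statement about limit points. Let $L_{d,n}$ be the set of limits of $(\lambda_1,\dots,\lambda_n)$ along sequences of closed connected hyperbolic $d$-manifolds with volume tending to infinity. Let $\Sigma_n(\theta)=\{x\in\R^n:0\le x_1\le\dots\le x_n\le\theta\}$.

\begin{corollary}\label{cor:limit}
For all $d\ge2$ and $n\ge1$ we have $\Sigma_n(\theta_d)\subset L_{d,n}\subset\Sigma_n\bigl((d-1)^2/4\bigr)$. In particular $L_{2,n}=\Sigma_n(1/4)$, and $\Sigma_n(0.952)\subset L_{3,n}\subset\Sigma_n(1)$.
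\end{corollary}

\begin{remark}[The constant $\theta_d$]
For $d\ge3$ the construction uses only that $\theta_d\le d-2$ and that $\lambda_1(X_m)\ge\theta_d$ for all large $m$. The stated values come from Blomer--Brumley \cite{BB} and Bergeron--Clozel \cite{BC}. The latter work rests on Arthur's classification. Without it, Burger--Sarnak \cite{BS} gives (2) with $(2d-3)/4$ in place of $\theta_d$. Selberg's conjecture over number fields would give $L_{3,n}=\Sigma_n(1)$. We do not determine $L_{d,n}$ unconditionally for any $d\ge3$, and we do not prescribe exact multiplicities.
\end{remark}

\subsection*{Method and earlier work}

For $d=2$ we begin with a large surface whose spectral gap is nearly $1/4$ and insert $n$ one-holed tori, shielded by wide collars. Each torus carries one eigenvalue, which can be tuned continuously. A topological argument then removes the error.

For $d\ge3$ no deformation is available. We begin instead with a disconnected cover of $X_m$ with $n+1$ components, and reglue it along random totally geodesic hypersurfaces during one unit of time. We use so many hypersurfaces that the number crossed by a segment is nearly proportional to its length. As a result, the mean and the variance of the change in a suitable averaging operator are, up to small errors, functions of the Laplacian of the current cover. In the coordinate $\alpha$ given by $\lambda=\alpha(d-1-\alpha)$, the $n$ extra zero eigenvalues then move at constant speeds, and no others come down. The speeds are the eigenvalues of a discrete Laplacian on the fibre, which we can choose freely.

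Apart from \cite{Muk}, the closest results known to us are the following.
\begin{itemize}
\item Magee \cite{Magee} showed that the spectral gaps of non-compact arithmetic surfaces are dense in $[0,1/4]$, and Hide--Petri \cite{HP} did so for closed arithmetic surfaces. These results concern $d=2$ and $n=1$. We borrow from them the idea of moving an eigenvalue by many small changes of a cover. Random double covers of graphs go back to Bilu--Linial \cite{BL}.
\item Hide--Magee \cite{HM} constructed closed surfaces with $\lambda_1\to1/4$, and Wu--Zhang--Zhu \cite{WZZ} obtained gaps $\lambda_i-\lambda_{i-1}$ near $1/4$. This accounts for vertices of $\Sigma_n(1/4)$. Our input for $d=2$ is the theorem of Anantharaman--Monk \cite{AM} on random surfaces; see the survey \cite{Petri}.
\item For regular graphs, Dong--McKenzie \cite{DM} determined the joint limit points of the top eigenvalues, as conjectured by Alon--Wei \cite{AW}. Section~\ref{sec:surfaces} follows their plan of attaching small pieces to a nearly optimal expander. Passing from approximate to exact spectra by topology is an idea of \cite{CdV}.
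\item The use of arithmetic hypersurfaces to produce covers is due to Millson \cite{Millson}. For the Crofton formula in $\HH^d$ see \cite{Rob}. Our estimate of trace moments is modelled on the proofs of matrix concentration inequalities.
\end{itemize}
The main new ingredient is the regluing process of Section~\ref{sec:higher} and its analysis. For $d\ge3$ we know of no earlier proof that even $L_{d,1}$ contains an interval.

\subsection*{Organization}
Section~\ref{sec:discrete} solves the discrete problem. Sections~\ref{sec:surfaces} and~\ref{sec:higher} give the constructions for $d=2$ and $d\ge3$, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. The upper bounds are in Section~\ref{sec:obstruction}, arbitrary targets in Section~\ref{sec:scale}, and an example in Section~\ref{sec:example}.

\section{Prescribing the Spectrum of a Hierarchical Laplacian}\label{sec:discrete}

Let $A=\Z/2^n\Z$, with unit group $A^\times$. For $b\in A$ let $(U_bf)(z)=f(z+b)$ on $\ell^2(A)$. Decompose
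\[
\ell^2(A)=E_0\oplus\dots\oplus E_n,
\]
where $E_j$ is spanned by the characters of order exactly $2^j$. The group $A^\times$ permutes these characters transitively, and $E_j$ is invariant under all affine maps $z\mapsto uz+b$ with $u\in A^\times$. The operator below is a hierarchical Laplacian of the kind familiar from Dyson's model.

\begin{lemma}\label{lem:discrete}
Let $0=a_0\le a_1\le\dots\le a_n$. There is an $A^\times$-invariant function $\nu:A\to[0,\infty)$ of total mass $a_n$ such that $\sum_b\nu(b)(1-U_b)$ acts on $E_j$ as the scalar $a_j$, for every $j$.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the uniform probability measure on the subgroup $2^{i-1}A$, and put $\nu=\sum_{i=1}^n(a_i-a_{i-1})\nu_i$. A character of order $2^j$ is non-trivial on $2^{i-1}A$ exactly when $i\le j$. So $\sum_b\nu_i(b)(1-U_b)$ acts on $E_j$ as $1$ if $i\le j$, and as $0$ otherwise.
\end{proof}

\section{Surfaces (\texorpdfstring{$d=2$}{d=2}): Inserting One-Holed Tori}\label{sec:surfaces}

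If $Z$ is a compact hyperbolic surface with geodesic boundary, let $\widehat Z$ be the complete surface obtained by attaching funnels. For a complete surface $X$, let $\lambda_0(X)$ be the bottom of the spectrum. Let $N_X(\lambda)$ be the largest dimension of a subspace of $H^1(X)$ on which the Rayleigh quotient is less than $\lambda$.

We use the following standard facts \cite{Borthwick}. The essential spectrum of $\widehat Z$ is $[1/4,\infty)$. Functions supported in a funnel have Rayleigh quotient at least $1/4$. Finally, $\lambda_0(\widehat Z)=1/4$ if the Poincar\'e series $\sum_\gamma e^{-\dist(o,\gamma o)/2}$ of its Fuchsian group converges.

\begin{lemma}\label{lem:pants}
Let $0<s_0\le s_1$ and $R>0$. There is $L_0$ such that the following holds for every pair of pants $P$ with boundary lengths $(s,L,L)$, where $s\in[s_0,s_1]$ and $L\ge L_0$. We have $\lambda_0(\widehat P)=1/4$, and the boundary geodesic of length $s$ has an embedded collar of half-width $R$ in $\widehat P$.
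\end{lemma}

\begin{proof}
The group of $\widehat P$ has index two in the group $G$ generated by reflections $r_1,r_2,r_3$ in three disjoint lines $m_1,m_2,m_3$. These lines bound a chamber, and their mutual distances are $d_{12}=s/2$ and $d_{13}=d_{23}=L/2$. Let $o$ be inside the chamber and let $\gamma=r_{i_1}\cdots r_{i_k}$ be a reduced word. The segment $[o,\gamma o]$ crosses translates of $m_{i_1},\dots,m_{i_k}$ in turn, so $\dist(o,\gamma o)\ge\sum_jd_{i_ji_{j+1}}$. For large $L$, uniformly in $s\ge s_0$, the matrix with zero diagonal and off-diagonal entries $e^{-d_{ij}/2}$ has all row sums less than $1$. Hence the Poincar\'e series converges.

The geodesic of length $s$ lifts to the line $l$ perpendicular to $m_1$ and $m_2$, which is invariant under $G'=\langle r_1,r_2\rangle$. The union of the $G'$-translates of the chamber contains $l$ and is bounded by the $G'$-translates of $m_3$. Its interior is disjoint from its translates by elements of $G$ outside $G'$. A segment from $m_3$ to $l$ either meets $m_1\cup m_2$ or ends within $s/2$ of $m_1$. Thus $\dist(l,m_3)\ge(L-s)/2$, which exceeds $R$ for large $L$.
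\end{proof}

\begin{lemma}\label{lem:tori}
Every one-holed torus $T$ satisfies $N_{\widehat T}(1/4)\le1$. On the Teichm\"uller space of one-holed tori with variable boundary length, $\lambda_0(\widehat T)$ is continuous and takes every value in $(0,1/4]$.
\end{lemma}

\begin{proof}
A complete hyperbolic surface of finite type with Euler characteristic $\chi<0$ has at most $-\chi$ eigenvalues in $[0,1/4]$ \cite{BMM}. This gives the first claim. Continuity holds because nearby Fenchel--Nielsen coordinates give surfaces that are bi-Lipschitz with constant near $1$.

If the boundary has length $s$, the test function $\max(0,1-\dist(\cdot,T))$ gives $\lambda_0(\widehat T)\le s\sinh(1)/2\pi$, which is arbitrarily small. At the other extreme, two long translations with perpendicular axes generate a one-holed torus group whose fundamental domain is bounded by four lines far from each other. Its Poincar\'e series converges as in Lemma~\ref{lem:pants}, so $\lambda_0=1/4$. The Teichm\"uller space is connected, so the values in between occur.
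\end{proof}

\begin{proposition}\label{prop:insert}
Let $\mathcal T$ be a compact subset of this Teichm\"uller space, let $0<v<1/4$, and let $0<\delta<1/4-v$. For each large $g$ there is a continuous map $(T_1,\dots,T_n)\mapsto S$ from $\mathcal T^n$ to the Teichm\"uller space of genus $g+n$ with the following property. Whenever $\lambda_0(\widehat T_1)\le\dots\le\lambda_0(\widehat T_n)\le v$,
\[
|\lambda_i(S)-\lambda_0(\widehat T_i)|\le\delta\quad(1\le i\le n),\qquad\lambda_{n+1}(S)\ge v-\delta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Construction.} Choose $R$ with $(\pi/2R)^2\le\delta$. Take $L_0$ from Lemma~\ref{lem:pants}, for an interval containing the boundary lengths of the tori in $\mathcal T$. Consider a Weil--Petersson random surface of genus $g\to\infty$. Three facts are known.
\begin{itemize}
\item With probability tending to $1$, it has $\lambda_1\ge v$ \cite{AM}.
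\item The number of primitive closed geodesics with length in $[L_0,L_0+1]$ converges in law to a Poisson variable of positive mean \cite{MP}.
\item With probability tending to $1$, these geodesics are simple and have pairwise disjoint embedded collars of half-width $2R$ \cite{MT}.
\end{itemize}
So for each large $g$ we may fix a surface $Y$ with $\lambda_1(Y)\ge v$ and with $n$ such geodesics $c_1,\dots,c_n$, of lengths $L_1,\dots,L_n$.

Let $P_i$ be the pair of pants with boundary lengths $(|\partial T_i|,L_i,L_i)$. Cut $Y$ along each $c_i$, glue $P_i$ to the two new boundary curves, and glue $T_i$ to the remaining boundary curve of $P_i$. Keep all the new twist parameters fixed. The result $S$ is connected, has genus $g+n$, and depends continuously on the $T_i$.

\emph{Step 2: Localization.} The two half-collars of $c_i$ are isometric to the initial parts, of width $2R$, of two funnels of $\widehat P_i$. Hence $\partial T_i$ has an outer half-collar of width $R$ in $S$, lying within distance $R$ of $P_i$.

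We define Lipschitz functions with $\phi_0^2+\sum_{i=1}^n(\phi_i^2+\psi_i^2)=1$. On $T_i$ put $\phi_i=1$. At depth $t\in[0,R]$ in the outer half-collar of $\partial T_i$, put $(\phi_i,\psi_i)=(\cos\frac{\pi t}{2R},\sin\frac{\pi t}{2R})$. On the rest of $P_i$ and of the half-collars of $c_i$ up to depth $R$, put $\psi_i=1$. At depth $R+t$ in these half-collars, put $(\psi_i,\phi_0)=(\cos\frac{\pi t}{2R},\sin\frac{\pi t}{2R})$. Elsewhere put $\phi_0=1$. With $\phi$ running over these $2n+1$ functions, the IMS localization identity gives
\begin{equation}\label{eq:IMS}
\sum_\phi\int|\nabla(\phi f)|^2=\int|\nabla f|^2+\int f^2\sum_\phi|\nabla\phi|^2\le\int|\nabla f|^2+\delta\int f^2 .
\end{equation}
The functions $\phi_0f$, $\phi_if$ and $\psi_if$ can be regarded as functions on $Y$, $\widehat T_i$ and $\widehat P_i$ respectively. Since $\lambda_0(\widehat P_i)=1/4$, we obtain
\[
N_S(\lambda-\delta)\le N_Y(\lambda)+\sum_iN_{\widehat T_i}(\lambda)\le1+\#\{i:\lambda_0(\widehat T_i)<\lambda\}\qquad(\lambda\le v).
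\]
Taking $\lambda=\lambda_0(\widehat T_i)$ and $\lambda=v$ proves the lower bounds.

\emph{Step 3: Upper bounds.} Let $f_i$ be the ground state of $\widehat T_i$. Apply \eqref{eq:IMS} on $\widehat T_i$ to the pair $\phi_i$, $(1-\phi_i^2)^{1/2}$. The second piece of $f_i$ is supported in the funnel, so its Rayleigh quotient is at least $1/4>\lambda_0(\widehat T_i)+\delta$. Therefore $\phi_if_i$ has Rayleigh quotient at most $\lambda_0(\widehat T_i)+\delta$. The function $\phi_0$ has Rayleigh quotient at most $\delta$ for large $g$, because the collars have bounded area. The functions $\phi_0,\phi_1f_1,\dots,\phi_if_i$ have essentially disjoint supports in $S$, so $\lambda_i(S)\le\lambda_0(\widehat T_i)+\delta$.
\end{proof}

\section{Higher Dimensions (\texorpdfstring{$d\ge3$}{d>=3}): Random Regluing of Covers}\label{sec:higher}

Put $h=(d-1)/2\ge1$ and $\Lambda(\alpha)=\alpha(d-1-\alpha)$. This function increases on $[0,h]$, and $\Lambda(1)=d-2\ge\theta_d$. Throughout the section we fix
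\begin{equation}\label{eq:data}
0<a_1\le\dots\le a_n<\beta<1\qquad\text{with}\qquad\Lambda(\beta)<\theta_d,
\end{equation}
and take $\nu$ from Lemma~\ref{lem:discrete}. The integer $m$ is large, and $r=m/6$. Constants $C$ may depend on $d$, $n$ and \eqref{eq:data}, but never on $m$ or on the cover. We write $\ell(x,y)$ for the distance in $\HH^d$.

\subsection{The congruence tower}\label{sec:tower}

Let $\cO=\Z[\sqrt2]$, with Galois conjugation $z\mapsto\bar z$, and let
\[
q(x)=-\sqrt2\,x_0^2+x_1^2+\dots+x_d^2,
\]
with bilinear form $\langle\cdot,\cdot\rangle$. The conjugate form $\bar q$ is positive definite. Identify $\HH^d$ with one sheet of $\{q=-1\}$ and fix $o\in\HH^d$. Set
\[
\Gamma_m=\{\gamma\in\SO(q,\cO):\gamma\equiv1\bmod2^m,\ \gamma\HH^d=\HH^d\},\qquad X_m=\Gamma_m\backslash\HH^d .
\]
The $\Gamma_m$ are cocompact lattices, normal in $\Gamma_0$, and
\begin{equation}\label{eq:vol}
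\Vol(X_m)\le C\,4^{(d+1)^2m}.
\end{equation}
We shall use twice that
\begin{equation}\label{eq:norm}
|z\bar z|\ge4^m\ge e^{8r}\qquad\text{for }0\ne z\in2^m\cO .
\end{equation}
Suppose that $\gamma\in\Gamma_m$ moves some point by at most $2r$. After conjugating in $\Gamma_0$, the entries of $\gamma-1$ are $O(e^{2r})$ and their Galois conjugates are $O(1)$. So $\gamma=1$ by \eqref{eq:norm}. Thus for large $m$ the space $X_m$ is a manifold with $\inj(X_m)>r\ge c_d\log\Vol(X_m)$.

For large $m$ the condition $\gamma\HH^d=\HH^d$ is automatic, so $\Gamma_m$ is a principal congruence subgroup. Indeed, $q$ is unimodular at odd primes and $\cO$ has class number one, so the spinor norm of $\gamma$ is represented by a unit. If $\gamma\equiv1\bmod 2^m$, this unit is a $2$-adic square and so has norm $+1$. It is positive at the definite place, hence at both real places.

\begin{theorem}[Blomer--Brumley \cite{BB}; Bergeron--Clozel \cite{BC}]\label{thm:gap}
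For all large $m$ we have $\lambda_1(X_m)\ge\theta_d$.
\end{theorem}

For $d=3$ this is the bound $\lambda_1\ge1-(7/32)^2$ for congruence $3$-manifolds. It follows from the exponent $7/64$ of \cite{BB} and the Jacquet--Langlands correspondence. By \cite{BC}, the spectrum of a congruence manifold defined by a quadratic form lies in $\{\Lambda(j):j\in\Z,\ 0\le j<h\}\cup[h^2-\frac14,\infty)$. For $d\ge4$ the non-zero elements of this set are at least $d-2$.

\begin{lemma}\label{lem:phi}
For large $m$ there is a surjective homomorphism $\varphi:\Gamma_m\to\cO/2^n\cO\cong A^2$ which vanishes on $\Gamma_{m+n}$ and on the stabilizer of every $v\in\cO^{d+1}$ with $v\equiv e_1\bmod2^n$.
\end{lemma}

\begin{proof}
Write $\gamma=1+2^mY$, and let $\varphi(\gamma)$ be the $e_2$-coordinate of $Ye_1$ modulo $2^n$. For $m\ge n$ this is a homomorphism vanishing on $\Gamma_{m+n}$. If $\gamma v=v$ then $Ye_1\equiv Yv=0\bmod 2^n$.

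By strong approximation for the spin group \cite[Theorem~7.12]{PR}, the closure of $\Gamma_0$ in $\SO(q,\Z_2[\sqrt2])$ is open. For large $m$ and any $c\in\cO$, it therefore contains the rotation of the $(e_1,e_2)$-plane with sine $2^mc$ and cosine $(1-4^mc^2)^{1/2}\equiv1\bmod 2^m$. An element of $\Gamma_0$ congruent to this rotation modulo $2^{m+n}$ lies in $\Gamma_m$ and is mapped to $c$.
\end{proof}

The group $A^\times$ is generated by $-1$ and $5$, so it is a quotient of $A^2$. Composing with $\varphi$, we fix a surjection $\rho:\Gamma_m\to A^\times$.

\subsection{Walls and a Crofton formula}

Put $H=e^{3r}$ and
\[
\cV=\{v\in\cO^{d+1}:v\equiv e_1\bmod2^n,\ 0<q(v)\le H^2,\ \bar q(\bar v)\le H^2\}.
\]
This set is $\Gamma_n$-invariant. A real vector $v$ with $q(v)>0$ defines a hyperplane $v^\perp\subset\HH^d$, which we call its \emph{wall}, and a crossing number
\[
\sigma_v(x,y)=\mathbf 1_{\langle y,v\rangle>0}-\mathbf 1_{\langle x,v\rangle>0}.
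\]
Walls of different vectors may intersect or coincide. Since $\sinh\dist(o,v^\perp)=|\langle o,v\rangle|/\sqrt{q(v)}$, the Euclidean norm of $v$ satisfies
\begin{equation}\label{eq:height}
|v|\le Ce^{\dist(o,v^\perp)}\sqrt{q(v)} .
\end{equation}
So each compact set meets the walls of only finitely many $v\in\cV$. In particular $\cV$ consists of finitely many $\Gamma_m$-orbits.

\begin{lemma}\label{lem:walls}
For large $m$ the following hold.
\begin{enumerate}
\item[(i)] \emph{(Wide collars)} For every $\Gamma_m$-orbit $W\subset\cV$ and every $x\in\HH^d$, at most one $v\in W$ has $\dist(x,v^\perp)\le r$.
\item[(ii)] \emph{(Crofton formula)} There is $w=w(m)>0$ such that $\ell_w(x,y):=w\sum_{v\in\cV}|\sigma_v(x,y)|$ satisfies
\[
|\ell_w(x,y)-\ell(x,y)|\le e^{-2r}\qquad\text{whenever }\ell(x,y)\le2r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $\Gamma_n$ is cocompact and normalizes $\Gamma_m$, so we may take $x$ in a fixed compact set. Let $v,v'\in W$ both have walls within distance $r$ of $x$. Then $v\equiv v'\bmod2^m$. Also $|v-v'|\le CHe^r$ by \eqref{eq:height}, and $|\bar v-\bar v'|\le CH$. Since $H^2e^r=e^{7r}$, \eqref{eq:norm} forces $v=v'$.

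(ii) Consider the region
\[
\Omega(x,y)=\{u:0<q(u)\le1,\ \sigma_u(x,y)\ne0\}\times\{u':\bar q(u')\le1\}\subset\R^{2d+2}.
\]
It is bounded by \eqref{eq:height}. Isometries of $\HH^d$ preserve Lebesgue measure on $\R^{d+1}$, so its volume depends only on $\ell(x,y)$. If $y\in[x,z]$ then $|\sigma_u(x,z)|=|\sigma_u(x,y)|+|\sigma_u(y,z)|$. Hence both the volume and $\ell_w$ are additive along geodesics, and the volume equals $c\,\ell(x,y)$ for a constant $c>0$.

The points $(v,\bar v)$ with $v\equiv e_1\bmod 2^n$ form a translate of a fixed lattice in $\R^{2d+2}$. The sum $\sum_{v\in\cV}|\sigma_v(x,y)|$ counts those that lie in $H\cdot\Omega(x,y)$. Let $x,y$ range over a fixed compact set. Then $\Omega(x,y)$ lies in a fixed ball, and its boundary lies in the union of two hyperplanes and three fixed quadrics. So the $O(1/H)$-neighbourhood of the boundary has volume $O(1/H)$, uniformly. The count is therefore
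\[
c'H^{2d+2}\bigl(\ell(x,y)+O(1/H)\bigr)
\]
with a constant $c'>0$. Put $w=1/(c'H^{2d+2})$. By $\Gamma_n$-invariance, $\ell_w=\ell+O(1/H)$ on all segments of length at most $1$. By additivity the error on segments of length at most $2r$ is $O(re^{-3r})$.
\end{proof}

\subsection{Labellings and the regluing process}

A \emph{labelling} is a map $\xi:\cV\to A$ with $\xi_{\gamma v}=\rho(\gamma)\xi_v$ for all $\gamma\in\Gamma_m$. The labellings form a finite abelian group. Put $\xi(x,y)=\sum_v\sigma_v(x,y)\xi_v$. Then
\[
\xi(x,y)+\xi(y,z)=\xi(x,z),\qquad\xi(\gamma x,\gamma y)=\rho(\gamma)\xi(x,y).
\]
Consequently $\gamma(x,z)=(\gamma x,\rho(\gamma)z+\xi(\gamma o,o))$ defines an action of $\Gamma_m$ on $\HH^d\times A$. The quotient $M_\xi$ is a cover of $X_m$ of degree $2^n$, possibly disconnected. As the action on $A$ is affine, there is a Laplace-invariant splitting
\begin{equation}\label{eq:split}
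L^2(M_\xi)=L^2_0(M_\xi)\oplus\dots\oplus L^2_n(M_\xi).
\end{equation}
Here $L_j^2(M_\xi)$ consists of the functions $G$ with $G(x,\cdot)\in E_j$ for all $x$. The summand $L_0^2(M_\xi)$ is $L^2(X_m)$.

\begin{lemma}\label{lem:start}
For $\xi=0$ and each $j$, the Laplacian on $L^2_j(M_0)$ has $0$ as a simple eigenvalue, and its other eigenvalues are at least $\theta_d$.
\end{lemma}

\begin{proof}
Expand $G(x,\cdot)$ in the characters of order $2^j$. Since $\rho$ is onto, $\Gamma_m$ permutes them transitively. So $G$ is determined by one coefficient, which is an arbitrary function invariant under the stabilizer $\Gamma'$ of that character. The spectrum is thus that of $\Gamma'\backslash\HH^d$. Since $\Gamma'\supset\Gamma_{m+n}$, Theorem~\ref{thm:gap} applies.
\end{proof}

Choose a vector $v_W$ in each $\Gamma_m$-orbit $W\subset\cV$. By Lemma~\ref{lem:phi}, for each $b\in A$ there is a unique labelling $\zeta^{W,b}$ that is supported on $W$ and takes the value $b$ at $v_W$. Let $(\xi_t)_{t\ge0}$ be the continuous-time Markov chain that starts at $0$ and jumps from $\xi$ to $\xi+\zeta^{W,b}$ at rate $w\nu(b)$. We abbreviate $\sum_{W,b}w\nu(b)F(\zeta^{W,b})$ to $\sum^*_\zeta F(\zeta)$. The state space is finite, so every function $\Phi$ of the labelling satisfies
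\begin{equation}\label{eq:dynkin}
\frac{d}{dt}\E\,\Phi(\xi_t)=\E\,\cL\Phi(\xi_t),\qquad\cL\Phi(\xi)=\sum\nolimits^*_\zeta\bigl(\Phi(\xi+\zeta)-\Phi(\xi)\bigr).
\end{equation}
From now on we fix $j\in\{1,\dots,n\}$ and write $a=a_j$.

\subsection{Averaging operators}

To compare different covers we move them to one Hilbert space. Let $\cH=L^2_j(M_0)$, viewed as a space of equivariant functions $F:\HH^d\to E_j$. The formula $G(x)=U_{\xi(o,x)}F(x)$ defines a unitary map $\cH\to L^2_j(M_\xi)$. Let $\Delta_\xi$ be the non-negative Laplacian, transported to $\cH$ by this map. For a bounded, symmetric, $\Gamma_m$-invariant kernel $g$ that vanishes when $\ell(x,y)$ is large, put
\[
T_\xi[g]F(x)=\int_{\HH^d}g(x,y)\,U_{\xi(x,y)}F(y)\,dy .
\]
In terms of $G$ this is ordinary integration against $g$. Schur's test gives $\|T_\xi[g]\|\le\sup_x\int|g(x,y)|\,dy$. If $g$ is radial, that is, a function of $\ell(x,y)$, then integration against $g$ multiplies every $\lambda$-eigenfunction on $\HH^d$ by
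\[
\hat g(\lambda)=\int g(o,y)\,\omega_\lambda(\ell(o,y))\,dy ,
\]
where $\omega_\lambda$ is the spherical function. In that case $T_\xi[g]=\hat g(\Delta_\xi)$.

Recall that $\omega_{\Lambda(\alpha)}(t)$ is the mean of $(e^t\sin^2\frac\vartheta2+e^{-t}\cos^2\frac\vartheta2)^{-\alpha}$ over $S^{d-1}$, with $\vartheta$ the polar angle. For real $\alpha$ it is convex in $\alpha$ and symmetric about $h$. The values $\lambda\ge h^2$ correspond to $\operatorname{Re}\alpha=h$. It follows that
\begin{equation}\label{eq:spherical}
|\omega_\lambda|\le\omega_{\Lambda(\alpha)}\quad\text{for }\lambda\ge\Lambda(\alpha),\qquad e^{-\alpha t}\le\omega_{\Lambda(\alpha)}(t)\le Ce^{-\alpha t},
\end{equation}
uniformly for $\alpha$ in a fixed compact subset of $[0,h)$.

Let $k_0$ be the kernel of averaging over balls of radius $r/2$, and let $k=k_0*k_0$. Then $k$ is a radial probability kernel that vanishes for $\ell>r$. For large $m$ we have $k\le1$. By \eqref{eq:spherical}, and with the same uniformity,
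\begin{equation}\label{eq:khat}
\hat k=\hat k_0^{\,2}\ge0,\qquad\hat k(\Lambda(\alpha))\asymp e^{-\alpha r},\qquad \hat k(\lambda)\le\hat k(\Lambda(\alpha))\quad\text{for }\lambda\ge\Lambda(\alpha).
\end{equation}
We shall follow the positive semidefinite operator $T_\xi$ down to the threshold $\tau$, where
\[
T_\xi:=T_\xi[k]=\hat k(\Delta_\xi),\qquad\tau:=\hat k(\Lambda(\beta))\asymp e^{-\beta r}.
\]
Its drift and variance will be given by the non-negative radial kernels
\[
k_1=\ell\cdot k,\qquad k_2(x,z)=\int k(x,y)k(y,z)\bigl(\ell(x,y)+\ell(y,z)-\ell(x,z)\bigr)\,dy .
\]

\begin{lemma}\label{lem:kernels}
If $0\le\lambda\le\Lambda(\beta)$, then $|\hat k_1(\lambda)-r\hat k(\lambda)|\le C\hat k(\lambda)$ and $|\hat k_2(\lambda)|\le C\hat k(\lambda)^2$. If $\lambda\ge\Lambda(\beta)$, then $|\hat k_1(\lambda)|\le r\tau$ and $|\hat k_2(\lambda)|\le C\tau^2$.
\end{lemma}

\begin{proof}
Let $\lambda=\Lambda(\alpha)$ with $0\le\alpha\le\beta$, and let $(g,R)$ be either $(k,r)$ or $(k*k,2r)$. Fix $\eta>0$ with $\beta+\eta<h$. Since $R-\ell\le\eta^{-1}e^{\eta(R-\ell)}$, the estimates \eqref{eq:spherical} and \eqref{eq:khat} give
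\[
0\le\int(R-\ell)\,g\,\omega_\lambda\le Ce^{\eta R}\,\hat g(\Lambda(\alpha+\eta))\le Ce^{-\alpha R}\le C\hat g(\lambda).
\]
For $g=k$ this is the bound on $\hat k_1$. For $g=k*k$ it gives the bound on $\hat k_2$, because $0\le k_2\le(2r-\ell)\cdot(k*k)$. For $\lambda\ge\Lambda(\beta)$ use $|\hat k_i(\lambda)|\le\hat k_i(\Lambda(\beta))$ and $k_1\le rk$.
\end{proof}

\subsection{Drift and variance}

Fix a labelling $\xi$. For a jump $\zeta=\zeta^{W,b}$ put $D_\zeta=T_{\xi+\zeta}-T_\xi$. For $f\in\cH$ put
\[
\mathsf u(f)=\sum\nolimits^*_\zeta(D_\zeta f,f)_{\cH},\qquad\mathsf v(f)=\sum\nolimits^*_\zeta\|D_\zeta f\|^2 .
\]
The point of the next proposition is that the drift carries a factor $r$ and the variance does not.

\begin{proposition}\label{prop:jump}
The following hold uniformly in $\xi$.
\begin{enumerate}
\item[(i)] $\|D_\zeta\|\le2\tau$ for every jump $\zeta$.
\item[(ii)] $\|T_\xi\|^2_{\HS}+\sum^*_\zeta\|D_\zeta\|_{\HS}^2\le Cr\Vol(X_m)$.
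\item[(iii)] Let $f$ be a unit eigenfunction of $\Delta_\xi$, with $T_\xi f=\mu f$. Then $\mathsf v(f)\le C(\mu+\tau)^2$, and
\[
|\mathsf u(f)+ar\mu|\le C\mu\quad\text{if }\mu>\tau,\qquad|\mathsf u(f)|\le(ar+C)\tau\quad\text{if }\mu\le\tau .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The self-adjoint operator $D_\zeta$ has kernel
\[
D_\zeta(x,y)=k(x,y)\,U_{\xi(x,y)}\bigl(U_{\zeta(x,y)}-1\bigr).
\]
If this is non-zero, then $\ell(x,y)\le r$ and $\sigma_v(x,y)\ne0$ for some $v\in W$. The wall $v^\perp$ is then within distance $r$ of both $x$ and $y$, so $v$ is unique by Lemma~\ref{lem:walls}(i). Thus $\zeta(x,y)=\sigma_v(x,y)\zeta_v=ub$, with a unit $u$ that does not depend on $b$.

(i) In Fermi coordinates about $v^\perp$ the metric is $dt^2+\cosh^2t\,g_{\HH^{d-1}}$. A direct computation shows that $\psi_v=(\cosh t)^{2-d}$ is an eigenfunction on $\HH^d$ with eigenvalue $d-2$. Let $\psi$ equal $\psi_v$ on the closed $r$-neighbourhood of $v^\perp$ for each $v\in W$, and $1$ elsewhere. By Lemma~\ref{lem:walls}(i) this is a well-defined, positive, $\Gamma_m$-invariant function. For $x$ in the neighbourhood of $v^\perp$,
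\[
\int\|D_\zeta(x,y)\|\psi(y)\,dy\le2\int k(x,y)\psi_v(y)\,dy=2\hat k(d-2)\psi(x)\le2\tau\psi(x),
\]
because $d-2>\Lambda(\beta)$. For all other $x$ the left side vanishes. Schur's test with weight $\psi$ gives (i).

(ii) Since $\inj(X_m)>r$, the squared Hilbert--Schmidt norms are the integrals of the squared kernels over $x$ in a fundamental domain and $y\in\HH^d$. The left side is therefore at most $C\iint k^2(1+\ell_w)$. Now use $k\le1$, $\int k=1$, and $\ell_w\le r+1$ on the support of $k$.

(iii) By Lemma~\ref{lem:discrete}, $\sum_b\nu(b)(U_{ub}-1)=-a$ on $E_j$ for every unit $u$. Summing over $W$ gives
\[
\sum\nolimits^*_\zeta D_\zeta=-a\,T_\xi[\ell_w\cdot k].
\]
Next suppose that $D_\zeta(x,y)D_\zeta(y,z)\ne0$. Both walls involved are within distance $r$ of $y$, so they come from the same $v\in W$, and $\sigma_v(y,z)=-\sigma_v(x,y)$. The product is then
\[
k(x,y)k(y,z)\,U_{\xi(x,z)}\,(2-U_{ub}-U_{-ub}).
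\]
Summing the last factor against $\nu$ gives $2a$. Moreover
\[
2|\sigma_v(x,y)||\sigma_v(y,z)|=|\sigma_v(x,y)|+|\sigma_v(y,z)|-|\sigma_v(x,z)| .
\]
Hence $\sum^*_\zeta D_\zeta^2=a\,T_\xi[k_2']$, where $k_2'$ is defined like $k_2$ with $\ell_w$ in place of $\ell$. Lemma~\ref{lem:walls}(ii) and Schur's test now give, in operator norm,
\begin{equation}\label{eq:key}
\sum\nolimits^*_\zeta D_\zeta=-a\,\hat k_1(\Delta_\xi)+O(e^{-2r}),\qquad\sum\nolimits^*_\zeta D_\zeta^2=a\,\hat k_2(\Delta_\xi)+O(e^{-2r}).
\end{equation}
Since $e^{-2r}\le C\tau^2$, the claims follow from Lemma~\ref{lem:kernels}.
\end{proof}

\subsection{Evolution of the spectrum}

We need a trace inequality of a standard type.

\begin{lemma}\label{lem:trace}
Let $T\ge0$ be compact, and let $D$ be self-adjoint and Hilbert--Schmidt. For $l\ge2$ and integers $s_1,\dots,s_l\ge0$ with sum $s$,
\[
|\Tr(T^{s_1}D\cdots T^{s_l}D)|\le\|D\|^{l-2}\Tr(T^sD^2).
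\]
\end{lemma}

\begin{proof}
Compressing to spans of eigenvectors of $T$ and passing to limits, we may assume that the dimension is finite and $T>0$. For $x\in\R^l$ let $N(x)$ be the supremum of $|\Tr(T^{z_1}D\cdots T^{z_l}D)|$ over $\operatorname{Re}z=x$. By the three lines theorem $N$ is log-convex. By cyclicity it therefore suffices to bound $N(s,0,\dots,0)$. There the trace has the form $\Tr(V_1T^{s/2}DV_2D\cdots V_lDT^{s/2})$ with unitaries $V_i$. This is at most $\|T^{s/2}D\|_{\HS}\|D\|^{l-2}\|DT^{s/2}\|_{\HS}$ in absolute value.
\end{proof}

\begin{theorem}[Motion of the low spectrum]\label{thm:flow}
Let $0<\delta<\min(a/2,(\beta-a)/4)$. With probability tending to $1$ as $m\to\infty$, the Laplacian on $L^2_j(M_{\xi_1})$ has exactly one eigenvalue below $\Lambda(\beta-2\delta)$, counted with multiplicity, and this eigenvalue lies in $[\Lambda(a-2\delta),\Lambda(a+2\delta)]$.
\end{theorem}

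\begin{proof}
For a labelling $\xi$, let $(f_i)_{i\ge0}$ be an orthonormal eigenbasis of $\Delta_\xi$. Write $T_\xi f_i=\mu_if_i$, numbered so that $\mu_0=\|T_\xi\|$. Fix an integer $K\ge3$, independent of $m$, to be chosen below. We follow the three functions
\[
\Phi_0(\xi)=\sum_{i\ge0}\mu_i^K,\qquad\Phi_1(\xi)=\sum_{i\ge1}\mu_i^K,\qquad\Psi(\xi)=\frac1{\mu_0+4\tau}.
\]
Constants $C_K$ may also depend on $K$.

\emph{Step 1: The drift of $\Phi_0$ and $\Phi_1$.} Let $p\in\{0,1\}$, and let $\Pi$ be the projection onto the closed span of the $f_i$ with $i\ge p$. Its range has codimension $p$, and $T_{\xi+\zeta}\ge0$. So the min-max principle gives
\[
\Phi_p(\xi+\zeta)\le\Tr\bigl((\Pi T_\xi\Pi+\Pi D_\zeta\Pi)^K\bigr).
\]
Expand the power. The word without $D_\zeta$ contributes $\Phi_p(\xi)$. To the words containing $D_\zeta$ at least twice, apply Lemma~\ref{lem:trace} on the range of $\Pi$, together with Proposition~\ref{prop:jump}(i). Summing over the jumps, we obtain
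\[
\cL\Phi_p(\xi)\le\sum_{i\ge p}\Bigl(K\mu_i^{K-1}\mathsf u(f_i)+2^K\sum_{l=2}^K(2\tau)^{l-2}\mu_i^{K-l}\,\mathsf v(f_i)\Bigr).
\]
We estimate the summands by Proposition~\ref{prop:jump}(iii). If $\mu_i>\tau$, the $i$th summand is at most $(-aKr+C_K)\mu_i^K$. If $\mu_i\le\tau$, it is at most
\[
-aKr\mu_i^K+C_K\tau^{K-2}\bigl(r\mu_i^2+\mathsf v(f_i)\bigr).
\]
By Proposition~\ref{prop:jump}(ii) and \eqref{eq:vol}, there is a constant $B$, independent of $K$, $m$ and $\xi$, such that
\begin{equation}\label{eq:B}
\tau^{-2}\sum_i\bigl(r\mu_i^2+\mathsf v(f_i)\bigr)\le e^{Br}.
\end{equation}
Therefore
\begin{equation}\label{eq:drift}
\cL\Phi_p\le(-aKr+C_K)\Phi_p+C_Ke^{Br}e^{-\beta Kr}.
\end{equation}

\emph{Step 2: Upper bounds.} At $\xi=0$, Lemma~\ref{lem:start} gives $\mu_0=1$ and $\mu_i\le\tau$ for $i\ge1$. So $\Phi_1(0)\le e^{Br}\tau^K$ by \eqref{eq:B}, and $\Phi_0(0)=1+\Phi_1(0)$. For large $m$ the coefficient $-aKr+C_K$ is negative. Integrating \eqref{eq:dynkin} and \eqref{eq:drift} over $0\le t\le1$, and using $a<\beta$, we get
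\[
\E\,\Phi_0(\xi_1)\le C_Ke^{Br}e^{-aKr},\qquad\E\,\Phi_1(\xi_1)\le C_Ke^{Br}e^{-\beta Kr}.
\]
Choose $K>B/\delta$. By Markov's inequality, with probability tending to $1$ we have at time $1$
\begin{equation}\label{eq:upper}
\mu_0\le e^{-(a-\delta)r},\qquad\mu_i\le e^{-(\beta-\delta)r}\quad\text{for all }i\ge1 .
\end{equation}

\emph{Step 3: The lower bound.} Put $Q=\mu_0+4\tau$ and $x_\zeta=(D_\zeta f_0,f_0)_{\cH}$. Then $\|T_{\xi+\zeta}\|\ge\mu_0+x_\zeta$ and $|x_\zeta|\le2\tau\le Q/2$. Hence
\[
\Psi(\xi+\zeta)\le\frac1{Q+x_\zeta}\le\frac1Q-\frac{x_\zeta}{Q^2}+\frac{2x_\zeta^2}{Q^3}.
\]
In both of its cases, Proposition~\ref{prop:jump}(iii) gives $-\mathsf u(f_0)\le(ar+C)Q$ and $\mathsf v(f_0)\le CQ^2$. Thus $\cL\Psi\le(ar+C)\Psi$. Since $\Psi(0)\le1$, it follows that $\E\,\Psi(\xi_1)\le Ce^{ar}$. So with probability tending to $1$ we have $\mu_0+4\tau\ge e^{-(a+\delta)r}$ at time $1$. As $a+\delta<\beta$, for large $m$ this implies
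\begin{equation}\label{eq:lower}
\mu_0\ge\tfrac12e^{-(a+\delta)r}.
\end{equation}

\emph{Step 4: Return to the Laplacian.} Assume \eqref{eq:upper} and \eqref{eq:lower}, and let $m$ be large. By \eqref{eq:khat}, for $0\le\alpha\le\beta$ we have $\hat k(\lambda)\ge C^{-1}e^{-\alpha r}$ if $\lambda\le\Lambda(\alpha)$, and $\hat k(\lambda)\le Ce^{-\alpha r}$ if $\lambda\ge\Lambda(\alpha)$. Taking $\alpha=a\pm2\delta$ places the Laplace eigenvalue of $f_0$ in the stated interval. Taking $\alpha=\beta-2\delta$ shows that the eigenvalues of all the other $f_i$ exceed $\Lambda(\beta-2\delta)$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Case $d=2$.} Choose $\eta>0$ so that the intervals $I_i=[\lambda_i^*-\eta,\lambda_i^*+\eta]$ are disjoint and lie in $(0,1/4)$. Choose $v<1/4$ larger than both $\lambda_n^*+\eta$ and $1/4-\varepsilon/2$. By Lemma~\ref{lem:tori} there are paths $T_i(t)$, $0\le t\le1$, of one-holed tori along which $\lambda_0(\widehat T_i(t))$ goes from the left endpoint of $I_i$ to the right endpoint. Passing to subpaths, we may assume that it stays in $I_i$.

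Apply Proposition~\ref{prop:insert} to the union of these paths, with $\delta<\min(\eta,\varepsilon/2,1/4-v)$. In each large genus we obtain a continuous family of surfaces $S_t$, $t\in[0,1]^n$, all with $\lambda_{n+1}(S_t)>1/4-\varepsilon$. The continuous function $\lambda_i(S_t)-\lambda_i^*$ is negative on the face $t_i=0$ and positive on the face $t_i=1$. By the Poincar\'e--Miranda theorem, these $n$ functions have a common zero.

\smallskip\noindent
\textbf{Case $d\ge3$.} Move the targets by less than $\varepsilon/2$, keeping their order, so that they lie in $(0,\theta_d)$. Write the new targets as $\Lambda(a_j)$ with $0<a_1\le\dots\le a_n<1$. Choose $\beta$ as in \eqref{eq:data} with $\Lambda(\beta)>\theta_d-\varepsilon$. Then choose $\delta$ so small that Theorem~\ref{thm:flow} applies for every $j$, that $\Lambda(\beta-2\delta)>\theta_d-\varepsilon$, and that $|\Lambda(a_j\pm2\delta)-\Lambda(a_j)|<\varepsilon/2$.

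For large $m$, some labelling $\xi$ satisfies the conclusion of Theorem~\ref{thm:flow} for all $j=1,\dots,n$ at once. By \eqref{eq:split} and Theorem~\ref{thm:gap}, the manifold $M=M_\xi$ has exactly $n+1$ eigenvalues below $\Lambda(\beta-2\delta)$. One is the zero eigenvalue of $X_m$. The others are positive, and the $j$th of them is within $\varepsilon/2$ of $\Lambda(a_j)$. This bound persists when they are sorted, because the $\Lambda(a_j)$ are non-decreasing. Since $0$ is a simple eigenvalue, $M$ is connected.

\smallskip\noindent
\textbf{Sharpness.} This is Proposition~\ref{prop:obstruction} below.
\end{proof}

\section{Obstructions to Larger Eigenvalues}\label{sec:obstruction}

\begin{proposition}\label{prop:obstruction}
Fix $n\ge1$.
\begin{enumerate}
\item[(i)] If $M_m$ are closed connected hyperbolic $d$-manifolds with $\Vol(M_m)\to\infty$, then $\limsup\lambda_n(M_m)\le(d-1)^2/4$.
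\item[(ii)] If $d\ge3$ and $M_m$ is any finite cover of $X_m$, then $\limsup\lambda_n(M_m)\le d-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) This is classical. The diameters tend to infinity. Cheng's theorem \cite{Cheng} bounds $\lambda_n(M_m)$ by the first Dirichlet eigenvalue of a ball of radius $\operatorname{diam}(M_m)/2n$ in $\HH^d$, which tends to $(d-1)^2/4$.

(ii) By Lemma~\ref{lem:walls}(i), the wall of any $v\in\cV$ projects to a closed two-sided hypersurface in $X_m$ with an embedded collar of half-width $r$. On this collar take $f=\chi\psi_v$, where $\psi_v=(\cosh t)^{2-d}$ and $\chi=1-|t|/r$. Integration by parts gives
\[
\int|\nabla f|^2=(d-2)\int f^2+r^{-2}\int_{|t|\le r}\psi_v^2 .
\]
The density $\psi_v^2\cosh^{d-1}t=(\cosh t)^{3-d}$ is non-increasing in $|t|$, so the last integral is at most $8\int f^2$. By Lemma~\ref{lem:phi} the collar has $4^n\ge n+1$ disjoint isometric lifts to $\ker\varphi\backslash\HH^d$. So this manifold has $\lambda_n\le d-2+8r^{-2}$. The same bound holds for its finite covers, which include all finite covers of $X_{m+n}$.
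\end{proof}

Corollary~\ref{cor:limit} follows from Theorem~\ref{thm:main} and part (i). For $d=2$ one also uses that the strictly increasing lists in $(0,1/4)$ are dense in $\Sigma_n(1/4)$.

\section{Arbitrary Targets at Fixed Curvature}\label{sec:scale}

\begin{corollary}\label{cor:scale}
Let $0<\lambda_1^*<\dots<\lambda_n^*$ be arbitrary, and fix $\kappa<-\lambda_n^*/\theta_d$.
\begin{enumerate}
\item If $d=2$, each large genus carries a metric of constant curvature $\kappa$ with $\lambda_i=\lambda_i^*$ for $1\le i\le n$.
\item If $d\ge3$, then for every $\varepsilon>0$ there is a closed connected $d$-manifold of constant curvature $\kappa$, with injectivity radius greater than $1/\varepsilon$, such that $|\lambda_i-\lambda_i^*|<\varepsilon$ for $1\le i\le n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the list $\lambda_i^*/|\kappa|$ with tolerance $\varepsilon/|\kappa|$, and multiply the metric by $1/|\kappa|$. In (2) the injectivity radius is at least $\inj(X_m)/\sqrt{|\kappa|}$.
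\end{proof}

In the other direction, Proposition~\ref{prop:obstruction}(i) shows that approximation at curvature $\kappa$ by manifolds of unbounded volume requires $|\kappa|\ge4\lambda_n^*/(d-1)^2$. Mukherjee asks in the introduction of \cite{Muk} whether every approximating family with $|\kappa|\to\infty$ must collapse. Applying (2) with $\kappa\to-\infty$ and $\varepsilon\to0$ shows that the answer is no.

\section{An Example: \texorpdfstring{$\{0,1,3\}$}{\{0,1,3\}} at Fixed Curvature}\label{sec:example}

In \cite{Muk} the list $\{0,1,3\}$ is approximated by surfaces with $\kappa\to-\infty$. By Corollary~\ref{cor:scale} it is attained exactly, in every large genus, at each curvature $\kappa<-12$. For $-12<\kappa<0$ it is attained in at most finitely many genera.

In dimension $6$ no rescaling is needed, since $\theta_6=4$. Here $\Lambda(\alpha)=\alpha(5-\alpha)$, so
\[
a_1=\frac{5-\sqrt{21}}2\approx0.209,\qquad a_2=\frac{5-\sqrt{13}}2\approx0.697 .
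\]
The fibre is $A=\Z/4\Z$, and the non-trivial jumps have weights $\nu(1)=\nu(3)=a_1/4$ and $\nu(2)=a_2/2-a_1/4$. The character of order $2$ produces the eigenvalue near $1$. The two characters of order $4$ are exchanged by $\rho$, and together they produce a single eigenvalue near $3$. We obtain four-sheeted covers $M_m\to X_m$, of curvature $-1$, with
\[
(\lambda_0,\lambda_1,\lambda_2,\lambda_3)(M_m)\longrightarrow(0,1,3,4).
\]
The last entry comes from Theorem~\ref{thm:main}(2) and Proposition~\ref{prop:obstruction}(ii).

\end{document}
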